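\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\bn}{\overline\nabla}
\newcommand{\nn}{\mathbf n}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}

\begin{document}

\title[The asymptotic Plateau problem in hyperbolic space]{The asymptotic Plateau problem for general curvature functions in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53C21. Secondary: 35J60, 53C40}
\keywords{Asymptotic Plateau problem, hypersurfaces of constant curvature, interior curvature estimates}

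\begin{abstract}
We solve the asymptotic Plateau problem $f(\kappa)=\sigma$ in $\HH^{n+1}$ for every elliptic, concave, homogeneous curvature function $f$, every $\sigma\in(0,1)$ and every smooth mean-convex boundary at infinity. This confirms a conjecture of Guan and Spruck. We also weaken mean convexity. For a domain contained in a ball of radius $R$, a smooth complete admissible vertical graph exists whenever the mean curvature of the boundary exceeds $-\sigma/((1-\sigma)R)$. Already for $f=H_k^{1/k}$, some such hypothesis is necessary, and the constant $\sigma/(1-\sigma)$ is the best one that is independent of the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $n\ge2$ and hyperbolic space is the half-space
\[
\HH^{n+1}=\{(x,x_{n+1})\in\RR^n\times\RR:x_{n+1}>0\},\qquad
\bar g=x_{n+1}^{-2}\sum_{i=1}^{n+1}dx_i^2 .
\]
Given a bounded smooth domain $\Omega\subset\RR^n$ and $\sigma\in(0,1)$, the asymptotic Plateau problem asks for a complete hypersurface with ideal boundary $\partial\Omega\times\{0\}$ whose principal curvatures satisfy $f(\kappa)=\sigma$. Here $f\in C^\infty(K)\cap C^0(\overline K)$ is a symmetric function on an open symmetric convex cone $K\subset\RR^n$, which has its vertex at the origin and contains the positive cone. We assume the standard conditions
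\begin{equation}\label{struct}
\begin{gathered}
f_i:=\partial f/\partial\kappa_i>0\ \text{ and }\ f>0\ \text{ in }K,\qquad f=0\ \text{ on }\partial K,\\
f\text{ is concave and homogeneous of degree one},\qquad f(1,\dots,1)=1.
\end{gathered}
\end{equation}
If $H_k$ is the normalized $k$-th elementary symmetric polynomial, then $H_k^{1/k}$ and all quotients $(H_k/H_l)^{1/(k-l)}$, $l<k$, satisfy \eqref{struct} on the cone $\Gamma_k=\{H_1>0,\dots,H_k>0\}$.

For a positive function $u$, let $\kappa[u]$ be the hyperbolic principal curvatures of its graph with respect to the upward normal, and put $\vt=(1+|Du|^2)^{-1/2}$. We call $u$ \emph{admissible} if $\kappa[u]\in K$. For vertical graphs the problem reads
\begin{equation}\label{P}
f(\kappa[u])=\sigma,\quad u>0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
Let $\cH$ be the average of the Euclidean principal curvatures of $\partial\Omega$, so that $\cH=1$ for the unit ball. Our main result is the following.

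\begin{theorem}\label{thm:main}
Let $f$ satisfy \eqref{struct} and let $\sigma\in(0,1)$. Let $\Omega$ be a smooth domain contained in a ball of radius $R$. Suppose that $\cH\ge-\mu$ on $\partial\Omega$, where
\begin{equation}\label{hyp}
0\le \mu R<\frac{\sigma}{1-\sigma}.
\end{equation}
Then \eqref{P} has an admissible solution $u\in C^\infty(\Omega)\cap C^1(\overline\Omega)$. Its graph is complete and has bounded principal curvatures, $u^2\in C^{1,1}(\overline\Omega)$, and
\[
\vt\ge\sigma-(1-\sigma)\mu R\quad\text{in }\Omega,\qquad \vt=\sigma\quad\text{on }\partial\Omega .
\]
If $\mu=0$, then $u$ is the only admissible solution in $C^2(\Omega)\cap C^0(\overline\Omega)$.
\end{theorem}

Thus a mean-convex domain is covered for all $\sigma\in(0,1)$, and an arbitrary bounded smooth domain for all $\sigma\in(\mu R/(1+\mu R),1)$. Hypothesis \eqref{hyp} can be neither dropped nor improved.

\begin{theorem}\label{thm:sharp}
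Let $f=H_k^{1/k}$, $K=\Gamma_k$ and $\sigma\in(0,1)$. Problem \eqref{P} has no admissible solution in $C^2(\Omega)\cap C^0(\overline\Omega)$ in the following cases.
\begin{enumerate}
\item $1\le k\le n-1$, and $\Omega=\{r<|x|<1\}$ with $r>0$ small in terms of $n,k,\sigma$.
\item $k\ge1$ and $\Lambda>\sigma/(1-\sigma)$ are given, $n$ is sufficiently large, and $\Omega$ is a suitable smooth domain in a ball of radius $R$ with $\cH\ge-\Lambda/R$.
\end{enumerate}
\end{theorem}

We do not treat equality in \eqref{hyp}, uniqueness for $\mu>0$, or hypersurfaces that are not vertical graphs.

The problem goes back to Anderson \cite{An} for minimal varieties. Constant mean curvature was treated by Nelli--Spruck \cite{NS}, Tonegawa \cite{To} and Guan--Spruck \cite{GS00}, and constant Gauss curvature by Labourie \cite{La} and Rosenberg--Spruck \cite{RS}. When $K$ is the positive cone, Guan--Spruck--Xiao \cite{GSX} proved existence for all $\sigma$ with no curvature condition on $\partial\Omega$. For a general cone and $\cH\ge0$, Guan and Spruck \cite{GS10} obtained the conclusions of Theorem~\ref{thm:main} when $\sigma>\sigma_0\approx0.3703$, and they conjectured that this restriction is unnecessary. Xiao \cite{Xi} lowered the threshold to about $0.146$.

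The whole interval has since been reached for particular functions $f$, again with $\cH\ge0$. Lu \cite{Lu} treated $H_{n-1}$, and Wang \cite{W1,W2,W3} treated $H_k/H_{k-1}$, $H_2$ and $H_{n-2}$. Mei and Yan \cite{MY} settled $H_k$ for all $2\le k\le n-1$; see also Wang \cite{W4}. Shi and Sui \cite{SS} settled the geometric mean of the $p$-fold sums of the curvatures. The case $\mu=0$ of Theorem~\ref{thm:main} proves the conjecture and contains all these existence results. In particular, the theorem of \cite{MY} corresponds to $\mu=0$ and $f=H_k^{1/k}$, with $\sigma^{1/k}$ in place of $\sigma$.

Let us outline the proof. As in \cite{GS10}, we first solve the problem with boundary value $\e>0$. To let $\e\to0$, the works above bound the curvature globally by its boundary values, which for small $\sigma$ requires algebraic properties of the particular $f$. We use an interior estimate instead. It needs nothing beyond \eqref{struct}, provided that some admissible graph cuts off a compact piece of the solution.

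\begin{theorem}\label{thm:int}
Let $f$ satisfy \eqref{struct}, and let $v\in C^2(\overline\Omega)$ be positive and admissible on $\overline\Omega$. Let $u\in C^\infty(\Omega)\cap C^0(\overline\Omega)$ be an admissible solution of $f(\kappa[u])=\sigma\in(0,1)$. Suppose that $t\ge0$ and $a>0$ are such that $u>v-t$ on $\partial\Omega$, while $u\ge a$ and $\vt\ge2a$ on $\{u<v-t\}$. Then
\[
(v-t-u)^\beta\,|\kappa[u]|\le C\qquad\text{on }\{u<v-t\},
\]
where $\beta$ and $C$ depend only on $n,K,\sigma,a$ and $v$.
\end{theorem}

The maximum principle computation behind this estimate is that of Sheng--Urbas--Wang \cite{SUW}, who used affine comparison functions in Euclidean space. Sui and Sun \cite{SuS} carried it over to $\HH^{n+1}$. For the Euclidean $H_k$ equations, Qiu--Yan \cite{QY} ($k=2$) and Zhou \cite{Zh} allowed admissible comparison graphs by a two-point argument, with constants independent of $D^2v$. Our constants depend on $D^2v$, and in return a one-point argument works for every $f$.

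The key point is then to find $v$. We take a single approximate solution of slightly smaller curvature $\sigma_1<\sigma$, and show that it stays a definite distance above all finer approximate solutions of curvature $\sigma$ on a given compact set. Mean convexity is relaxed by means of an explicit positive supersolution of the linearized equation, which is available under \eqref{hyp}.

\section{Preliminaries}

\subsection{Notation and conventions}
Let $\Sigma$ be the graph of $u>0$. Its upward Euclidean unit normal is $\nu=\vt(-Du,1)$, and its hyperbolic unit normal is $\nn=u\nu$. We write $\bn$ and $\nabla$ for the connections of $\HH^{n+1}$ and $\Sigma$, and $h_{ij}=\bar g(\bn_{e_i}e_j,\nn)$. Subscripts on functions denote covariant derivatives in an orthonormal frame $e_1,\dots,e_n$ of $\Sigma$, which diagonalizes $h$ at the point considered unless we say otherwise. Partial derivatives are written $u_{x_i}$, and $E_1,\dots,E_{n+1}$ is the standard basis.

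The curvatures $\kappa[u]$ are the eigenvalues of
\begin{equation}\label{A}
A[u]=\vt\,(I+u\,\gamma\,D^2u\,\gamma),\qquad \gamma=(I+Du\otimes Du)^{-1/2};
\end{equation}
see \cite[Section 2]{GS10}. Hence $A[u]\le A[v]$ at a point where $v$ touches $u$ from above, and
\begin{equation}\label{transl}
A[u-t]=\Big(1-\frac tu\Big)A[u]+\frac tu\,\vt I\qquad(0\le t<u).
\end{equation}
The tensor $h_{ij;l}$ is totally symmetric, and
\begin{equation}\label{com}
h_{11;ii}=h_{ii;11}+(\kappa_1\kappa_i-1)(\kappa_1-\kappa_i).
\end{equation}

\subsection{The curvature operator}
Let $\cK$ be the set of symmetric matrices with eigenvalues in $K$, and let $F(A)$ be the value of $f$ at the eigenvalues of $A$. Then $\cK$ is an open convex cone, stable under adding nonnegative matrices, and $F$ is smooth, increasing and concave on $\cK$ \cite{CNS}. Put
\[
T=\sum f_i,\qquad S=\sum f_i\kappa_i^2,\qquad S^-=\sum f_i(\kappa_i^-)^2,\qquad \kappa_i^\pm=\max(\pm\kappa_i,0).
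\]
By concavity and homogeneity,
\begin{equation}\label{conc}
F^{ij}(A)B_{ij}\ge F(B)>0\qquad(A,B\in\cK).
\end{equation}
Together with Euler's identity and the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{basic}
\sum f_i\kappa_i=f\le H_1,\qquad T\ge1,\qquad ST\ge f^2 .
\end{equation}
Order the curvatures so that $\kappa_1\ge\dots\ge\kappa_n$. Then $f_1\le\dots\le f_n$ and $|\kappa_i|\le(n-1)\kappa_1$. If $A$ is diagonal, the formula for the second derivatives of $F$ \cite[Theorem 5.1]{And} and concavity give
\begin{equation}\label{second}
-F^{ij,kl}B_{ij}B_{kl}\ge2\sum_{\kappa_i<\kappa_1}\frac{f_i-f_1}{\kappa_1-\kappa_i}B_{1i}^2
\end{equation}
for every symmetric $B$. Finally, as in \cite[Lemma 1.1]{GS10},
\begin{equation}\label{omit}
\sum_{i\ne j}f_i\kappa_i^2\ge\frac1nS^-\qquad\text{for every }j.
\end{equation}
This is clear if $\kappa_j\ge0$. If $\kappa_j<0$, then $f_n|\kappa_n|\le\sum_{i<n}f_i\kappa_i$, so $f_n\kappa_n^2\le(n-1)\sum_{i<n}f_i\kappa_i^2$. Thus $f_j\kappa_j^2\le f_n\kappa_n^2\le(1-1/n)S$.

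\subsection{Formulas and barriers for vertical graphs}
Let $\Sigma$ be an admissible graph on which $f(\kappa)=s$ is constant. Set
\[
L=F^{ij}\nabla_{ij},\qquad J=L+S-T,\qquad V=\frac1u,\qquad W=\frac\vt u .
\]
The restriction to $\Sigma$ of an ambient function $\phi$ satisfies
\begin{equation}\label{amb}
\phi_{ij}=\bn^2\phi(e_i,e_j)+h_{ij}\bn_\nn\phi,\qquad
L\phi=F^{ij}\bn^2\phi(e_i,e_j)+s\bn_\nn\phi .
\end{equation}

\begin{lemma}\label{lem:id}
If $\Sigma$ is smooth, then $\sum u_i^2/u^2=1-\vt^2$, and
\begin{enumerate}
\item $W_i=h_{ij}V_j$, \ $LV=TV-sW$, \ $LW=sV-SW$;
\item $\vt_i=(\vt-\kappa_i)u_i/u$ and $L\vt=s(1+\vt^2)-\vt(S+T)+2\sum f_i(\vt-\kappa_i)u_i^2/u^2$;
\item the linearization of $u\mapsto F(A[u])$ is $\dot u\mapsto J(W\dot u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ambient function $V=1/x_{n+1}$ satisfies $\bn^2V=V\bar g$, $|\bn V|=V$ and $\bn_\nn V=-W$. This gives the first identity, $V_{ij}=V\delta_{ij}-Wh_{ij}$, and $W_i=h_{ij}V_j$. Differentiating again and using $F^{ij}h_{ij;l}=0$ proves (1). Part (2) follows from $\vt=W/V$. The variation $\dot u$ has normal speed $\varphi=W\dot u$, and normal speed $\varphi$ changes the shape operator at the rate $\varphi_{ij}+\varphi(h_{il}h_{lj}-\delta_{ij})$. The tangential part does not contribute because $F$ is constant on $\Sigma$. This proves (3).
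\end{proof}

For $q\in\RR^n$ and $r>0$, the function
\[
V_{q,r}(X)=\frac{r^2-|X-(q,0)|^2}{2r\,x_{n+1}}
\]
is the hyperbolic sine of the signed distance to the hemisphere over $B_r(q)$. Therefore
\begin{equation}\label{Vqr}
\bn^2V_{q,r}=V_{q,r}\,\bar g,\qquad |\bn V_{q,r}|^2=1+V_{q,r}^2 .
\end{equation}
For $s\in(0,1)$ put $c_s=s/\sqrt{1-s^2}$. The set $\{V_{q,r}>\pm c_s\}$ is the part in $\HH^{n+1}$ of the Euclidean ball with center $(q,\mp rc_s)$ and radius $r/\sqrt{1-s^2}$. Its boundary has all principal curvatures equal to $s$, with respect to the outer normal for the upper sign and the inner normal for the lower sign. The top of $\{V_{q,r}>c_s\}$ is at height $r\sqrt{(1-s)/(1+s)}$. These are the barriers of \cite[Section 3]{GS10}.

\begin{lemma}\label{lem:bar}
Let $u\in C^2(\Omega)\cap C^0(\overline\Omega)$ be admissible, with $f(\kappa[u])=s\in(0,1)$ in $\Omega$ and $u=\e$ on $\partial\Omega$.
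\begin{enumerate}
\item If $\e>0$ and $\Omega\subset B_R(0)$, then $\e\le u\le M_s:=R\sqrt{(1-s)/(1+s)}+\e$.
\item If $\e>0$ and $B_r(q)\subset\Omega$, then $V_{q,r}\le c_s$ on $\Sigma$.
\item If $\e=0$ and $B_r(q)\cap\Omega=\emptyset$, then $V_{q,r}\le-c_s$ on $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At an interior minimum we would have $A[u]\ge I$, which is impossible. Now let $0<s'<s$. The sets $\{V_{0,r}>c_{s'}\}$ contain $\Sigma$ for large $r$, and contain $\partial\Sigma$ as long as $r>R+\e\sqrt{(1+s')/(1-s')}$. As $r$ decreases in this range, a first contact would give $A[u]\le s'I$, which is impossible. Let $s'\to s$.

(2) We have $V_{q,r}<0$ on $\partial\Sigma$. At a positive maximum, \eqref{amb} and \eqref{Vqr} give $0\ge V_{q,r}-s(1+V_{q,r}^2)^{1/2}$.

(3) For $0<s'<s$ and $\rho<r$, the balls $\{V_{q,\rho}\ge-c_{s'}\}$ stay away from $\partial\Omega\times\{0\}$, and they miss $\Sigma$ for small $\rho$. As $\rho$ increases, a first contact would occur from the upper side of $\Sigma$ and would again give $A[u]\le s'I$. Let $\rho\to r$ and $s'\to s$.
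\end{proof}

\section{Proofs of Theorem \ref{thm:int} and Theorem \ref{thm:main}}

\subsection{The curvature estimate}
We begin with a version for an abstract cutoff function.

\begin{proposition}\label{prop:cut}
Let $\Sigma$ be a smooth admissible graph, possibly with boundary, on which $f(\kappa)=s\in(0,1)$. Let $\eta\le1$ be a $C^2$ function on $\Sigma$ such that $\{\eta>0\}$ has compact closure in $\Sigma$. Suppose that on $\{\eta>0\}$
\begin{equation}\label{cut}
\vt\ge2a>0,\qquad|\nabla\eta|\le\Lambda,\qquad L\eta\ge\Lambda^{-1}T-\Lambda .
\end{equation}
Then there are constants $\beta$ and $C$, depending only on $n,a,\Lambda$ and a positive lower bound for $s$, such that
\[
\max_\Sigma\,(\eta^+)^\beta|\kappa|\le C\Big(1+\max_{\partial\Sigma}\,(\eta^+)^\beta|\kappa|\Big).
\]
The last term is omitted if $\partial\Sigma=\emptyset$.
\end{proposition}

\begin{proof}
Let $\beta\ge4$, and maximize $\eta^\beta h(e,e)/(\vt-a)$ over unit tangent vectors $e$ at points of $\{\eta>0\}$. Since $a\le\vt-a\le1$, it suffices to bound $\eta\kappa_1$ when the maximum is attained at an interior point $X_0$. Choose a principal frame at $X_0$ with $e_1=e$, and extend it by parallel transport along radial geodesics. Then
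\[
\mathcal G=\log h_{11}+\beta\log\eta-\log(\vt-a)
\]
has a local maximum at $X_0$. There we put
\[
\xi_i=\frac{h_{11;i}}{\kappa_1},\qquad y_i=\frac{\vt_i}{\vt-a},\qquad z_i=\frac{\eta_i}\eta,
\]
so that $\xi_i+\beta z_i=y_i$. Differentiating the equation twice and using \eqref{com}, we get
\[
\sum f_ih_{11;ii}=-F^{ij,kl}h_{ij;1}h_{kl;1}+s(1+\kappa_1^2)-\kappa_1(S+T).
\]
By \eqref{second}, the inequality $L\mathcal G\le0$ implies
\begin{equation}\label{max}
0\ge s\kappa_1-(S+T)-\frac{L\vt}{\vt-a}+\beta\frac{L\eta}\eta+\sum_i\mathcal E_i,
\end{equation}
where
\[
\mathcal E_i=f_i(y_i^2-\xi_i^2-\beta z_i^2)+2\kappa_1\frac{f_i-f_1}{\kappa_1-\kappa_i}\,\xi_i^2 .
\]
The last term is nonnegative, and it is omitted when $\kappa_i=\kappa_1$. By Lemma~\ref{lem:id} and $T\ge1$,
\[
-(S+T)-\frac{L\vt}{\vt-a}\ge aS-\frac2a\Big(1+T+\sum f_i|\kappa_i|\Big)\ge\frac a2S-C_0T,
\]
with $C_0=C_0(a)$. We divide the indices into two cases.

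\smallskip\noindent\textbf{Case 1:} $f_i\kappa_1^2>25S$. Then $f_1<f_i/25$ and $|\kappa_i|<\kappa_1/5$, so the last term of $\mathcal E_i$ is at least $\frac85f_i\xi_i^2$. Also $\beta z_i^2=(y_i-\xi_i)^2/\beta\le\frac12(y_i^2+\xi_i^2)$. Hence $\mathcal E_i\ge0$.

\smallskip\noindent\textbf{Case 2:} $f_i\kappa_1^2\le25S$. Since $y_i^2\le2a^{-2}(1+\kappa_i^2)$,
\[
\mathcal E_i\ge f_i\big(2\beta y_iz_i-(\beta^2+\beta)z_i^2\big)
\ge-\frac a4f_i(1+\kappa_i^2)-C(a,\beta)\frac S{\kappa_1^2}z_i^2 .
\]

\smallskip
Now fix $\beta\ge\max\{4,\Lambda(C_0+a)\}$. By \eqref{cut} and $\eta\le1$, the terms in \eqref{max} that contain $T$ have a nonnegative sum. Therefore
\[
0\ge\Big(s\kappa_1-\frac{\beta\Lambda}\eta\Big)+\Big(\frac a4-\frac C{\eta^2\kappa_1^2}\Big)S,
\]
and $\eta\kappa_1\le C$ at $X_0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:int}}]
Consider $\psi=v(x)-x_{n+1}$ on the compact set
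\[
Q=\{(x,x_{n+1}):x\in\overline\Omega,\ a\le x_{n+1}\le v(x)\}.
\]
The level set of $\psi$ through a point of $Q$ is a downward translate of the graph of $v$. By \eqref{transl} it is admissible at that point. By \eqref{amb}, the restriction of $\bn^2\psi$ to $\Pi=\ker d\psi$ is $|\bn\psi|$ times its second fundamental form. By compactness there is $c>0$ such that
\[
B:=(\bn^2\psi-2c\bar g)|_\Pi\in\cK\qquad\text{on }Q.
\]
We have $|\bn\psi|\ge a$ on $Q$. Absorbing the mixed terms by the Cauchy--Schwarz inequality, we obtain, with respect to the splitting $\Pi\oplus\Pi^\perp$,
\[
\bn^2\psi+N\,d\psi\otimes d\psi-c\bar g\ \ge\ B\oplus(Na^2-C).
\]
Fix $N$ so large that $Na^2-C$ exceeds all eigenvalues of $B$ on $Q$. By Cauchy's interlacing theorem, the restriction of the right side to \emph{any} hyperplane has ordered eigenvalues at least those of $B$. Hence the restriction of the left side to any hyperplane lies in $\cK$.

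Let $\eta=e^{-N\max v}(e^{N(\psi-t)}-1)\le1$. The set $\Sigma\cap\{\eta>0\}$ lies in $Q$ and has compact closure in $\Sigma$. On it,
\[
\bn^2\eta=\lambda\,(\bn^2\psi+N\,d\psi\otimes d\psi),\qquad Ne^{-N\max v}\le\lambda\le N.
\]
By \eqref{conc} and \eqref{amb}, $L\eta\ge c\lambda T-|\bn\eta|$. So \eqref{cut} holds with a controlled constant $\Lambda$. Since $\eta\ge Ne^{-N\max v}(v-t-u)$ on $\Sigma$, the theorem follows from Proposition~\ref{prop:cut}.
\end{proof}

\subsection{The approximating problems}
For the rest of this section we assume the hypotheses of Theorem~\ref{thm:main}, with $\Omega\subset B_R(0)$. By \eqref{hyp} we can fix $\sigma_1\in(0,\sigma)$ such that
\[
4a:=\sigma_1-(1-\sigma_1)\mu R>0 .
\]
For $s\in[\sigma_1,1]$ and $\e>0$ consider
\begin{equation}\label{Pe}
f(\kappa[u])=s\quad\text{in }\Omega,\qquad u=\e\quad\text{on }\partial\Omega,
\end{equation}
and put $b_s=\mu\sqrt{1-s^2}+2\mu^2\e$. Since $b_sM_s\le(1-s)\mu R+C\e$, for small $\e$ we have
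\begin{equation}\label{bM}
s-b_sM_s\ge2a\qquad\text{for all }s\in[\sigma_1,1].
\end{equation}

\begin{proposition}\label{prop:approx}
For each sufficiently small $\e>0$ there are admissible solutions $u^{s,\e}\in C^\infty(\overline\Omega)$ of \eqref{Pe}, depending continuously on $s\in[\sigma_1,1]$ in $C^2(\overline\Omega)$, such that $u^{1,\e}\equiv\e$ and
\begin{equation}\label{grad}
\vt\ge s-b_su^{s,\e}\ge2a .
\end{equation}
\end{proposition}

For $\mu=0$ this is due to Guan and Spruck \cite{GS10}. Their proof uses $\vt\ge s$, which is not available to us, so we give the whole argument. Step 3 adapts \cite[Section 5]{GS10}, which in turn uses an idea of Ivochkina--Lin--Trudinger \cite{ILT}.

\begin{proof}
Let $u\in C^\infty(\overline\Omega)$ be an admissible solution of \eqref{Pe} with $s\in[\sigma_1,1)$. At a boundary point we use coordinates centered there, with $E_n$ the inner normal, and a frame in which $e_n$ is the inner conormal of $\Sigma$. Let $k_{pl}$, $p,l<n$, be the second fundamental form of $\partial\Omega$. Since $u\ge\e$, we have $u_{x_px_l}=-|Du|k_{pl}$ at that point. Thus
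\begin{equation}\label{tang}
h_{pl}=\vt\delta_{pl}-\e\sqrt{1-\vt^2}\,k_{pl}\qquad(p,l<n).
\end{equation}

\smallskip\noindent\textbf{Step 1: the gradient estimate.}
Let $\zeta=W-sV=(\vt-s)/u$. By Lemma~\ref{lem:id} and \eqref{basic},
\begin{equation}\label{Lzeta}
L\zeta=sV(1-T)+W(s^2-S)\le-s(T-1)\Big(V-\frac{sW}T\Big)\le0 .
\end{equation}
So $\zeta$ attains its minimum at a boundary point. Suppose that this minimum is negative. Then $\vt<1$ there, so $\nabla V=V_ne_n$ with $V_n<0$. From $0\le\zeta_n=(h_{nn}-s)V_n$ we get $h_{nn}\le s$. Since $H_1\ge s$, it follows that $\sum_{l<n}h_{ll}\ge(n-1)s$. By \eqref{tang}, this means $\zeta\ge\sqrt{1-\vt^2}\,\cH$. Hence
\[
\zeta^2\le\mu^2(1-\vt^2)\le\mu^2(1-s^2)+2\mu^2\e|\zeta|,
\]
and so $|\zeta|\le b_s$ at that point. Thus $\zeta\ge-b_s$ on $\Sigma$. With Lemma~\ref{lem:bar}(1) and \eqref{bM}, this proves \eqref{grad}.

\smallskip\noindent\textbf{Step 2: the linearized operator.}
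By \eqref{bM} we can choose $b$ with $b_s<b\le s/M_s$. Then $\varphi=\zeta+b>0$ and $sV\ge b$ on $\Sigma$. The equality in \eqref{Lzeta}, with $W=sV+\zeta$, gives
\[
J\varphi=-(sV-b)(S+T-1-s^2)-b(T-1)-\varphi\,(T-s^2).
\]
By \eqref{basic}, $S+T\ge s^2/T+T\ge1+s^2$. Hence $J\varphi\le0$, and the operator $w\mapsto J(\varphi w)$ has a nonpositive coefficient of order zero. By Lemma~\ref{lem:id}(3), the linearized Dirichlet problem is uniquely solvable. The same holds at $s=1$, $u\equiv\e$, where $J=L$.

\smallskip\noindent\textbf{Step 3: the boundary estimate.}
Let $s\le s_*<1$. In this step and the next, constants may depend on $\e$ and $s_*$ unless we say otherwise. Define
\[
\cL w=Lw+\frac2W\sum f_i\kappa_iV_iw_i,\qquad \cL^+w=Lw+\frac2W\sum f_i\kappa_i^+V_iw_i .
\]
By Lemma~\ref{lem:id}, $J(Ww)=W\cL w+(sV-TW)w$. If $Z$ is a Killing field of $\RR^n$, its flow preserves the equation, so $J(W\,Zu)=0$. Thus $|\cL(Zu)|\le CT|Zu|$.

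Fix a boundary point and an index $p<n$. Let $Z=\partial_{x_p}+\sum_{l<n}k_{pl}(x_l\partial_{x_n}-x_n\partial_{x_l})$, with $k_{pl}$ evaluated at the origin. On $\partial\Omega$ we have $|Zu|+\sum_{l<n}u_{x_l}^2\le C|x|^2$. So for large $N$ the function
\[
\phi=\pm Zu+\sum_{l<n}u_{x_l}^2-N|x|^2
\]
is nonpositive on $\partial\Omega$ and vanishes at $0$. It is bounded, and
\[
\cL\phi\ge2\sum_{l<n}\sum_if_i(\nabla_iu_{x_l})^2-C\sum f_i(1+|\kappa_i|).
\]
Let $\tilde e_i=e_i/u$, which are Euclidean unit vectors, and let $X_l=E_l+u_{x_l}E_{n+1}$. From $u_{x_l}=-\nu^l/\vt$ and $D_{e_i}\nu=(\vt-\kappa_i)\tilde e_i$ we get
\[
\nabla_iu_{x_l}=\frac{\kappa_i-\vt}\vt\,\langle\tilde e_i,X_l\rangle .
\]
The vectors $X_l$, $l<n$, span a hyperplane of $T\Sigma$, and their Gram matrix is at least $I$. If $\omega\in T\Sigma$ is a Euclidean unit normal of this hyperplane, then $\sum_{l<n}\langle\tilde e_i,X_l\rangle^2\ge1-\langle\tilde e_i,\omega\rangle^2$. This is at least $\frac12$ for all $i$ except possibly one index $j$. By \eqref{omit},
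\[
2\sum_{l<n}\sum_if_i(\nabla_iu_{x_l})^2\ge\sum_{i\ne j}f_i(\kappa_i-\vt)^2\ge\frac{S^-}{2n}-T .
\]
Moreover $\sum f_i|\kappa_i|=s+2\sum f_i\kappa_i^-\le T+2\sqrt{TS^-}$, and $|\cL^+\phi-\cL\phi|\le C(S^-\sum f_i\phi_i^2)^{1/2}$. Consequently
\[
\cL^+\phi\ge-C_1\Big(T+\sum f_i\phi_i^2\Big),\qquad\text{and so}\qquad\cL^+e^{C_1\phi}\ge-CT .
\]
On the other hand, $\cL^+V\ge LV\ge(1-s_*)VT$. For large $C_2$, the function $e^{C_1\phi}-1+C_2(V-1/\e)$ is therefore a subsolution of $\cL^+$. It is nonpositive on $\partial\Omega$, hence in $\Omega$, and it vanishes at $0$. Its derivative in the direction $E_n$ gives $|u_{x_px_n}(0)|\le C$. Thus $|h_{pn}|\le C$.

By \eqref{grad} and \eqref{tang}, $(h_{pl})\ge(s-C_3\e)I$ on $\partial\Omega$, with $C_3$ independent of $\e$ and $s$. Since $f_n>0$, there is $\delta\in(0,1)$ with $f(1-\delta,\dots,1-\delta,2)>1$. We require $2C_3\e\le\sigma_1\delta$. If $h_{nn}$ exceeded a controlled constant, we would have $h\ge s\operatorname{diag}(1-\delta,\dots,1-\delta,2)$, and then $F(h)>s$. So $h_{nn}\le C$. Since $H_1>0$, we conclude that $|\kappa|\le C$ on $\partial\Sigma$.

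\smallskip\noindent\textbf{Step 4: existence.}
The function $\eta=\e V$ satisfies $\e/M_s\le\eta\le1$, $|\nabla\eta|\le1$ and $L\eta\ge\eta T-1$. By Proposition~\ref{prop:cut}, $|\kappa|\le C$ on $\Sigma$. Hence $u$ is bounded in $C^2(\overline\Omega)$, and $\kappa$ stays in a compact subset of $K$. The global Evans--Krylov and Schauder estimates \cite[Chapter 17]{GT} bound all higher derivatives, uniformly for $s\in[\sigma_1,s_*]$. By Step 2 and the implicit function theorem, a branch of solutions starts from $u^{1,\e}\equiv\e$. By these bounds and Step 2, it continues down to $s=\sigma_1$.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Let $d=\operatorname{dist}(\cdot,\partial\Omega)$, $\Omega_\delta=\{x\in\Omega:d>\delta\}$ and $m(s)=\sqrt{1-s^2}/s$. The constants $c,C>0$ below do not depend on $\e$ or $s$.

By \eqref{grad}, $|Du^{s,\e}|\le1/(2a)$, and so $u^{s,\e}\le\e+d/(2a)$. Using \eqref{grad} again, for $s\ge\sigma$ we get $|Du^{s,\e}|=m(\vt)\le m(\sigma)+C(\e+d)$. Integration along a shortest segment to $\partial\Omega$ gives
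\begin{equation}\label{upper}
u^{s,\e}\le m(\sigma)d+Cd^2+C\e\qquad(\sigma\le s\le1).
\end{equation}
Lemma~\ref{lem:bar}(2) says that $u^2+2ru/m(s)\ge r^2-|x-q|^2$ for $u=u^{s,\e}$ whenever $B_r(q)\subset\Omega$. We apply this to the ball $B_{d(x)}(x)$, and to interior balls of fixed radius tangent to $\partial\Omega$. This gives
\begin{equation}\label{lower}
u^{s,\e}\ge cd,\qquad u^{s,\e}\ge m(s)d-Cd^2\qquad(s=\sigma_1\text{ or }s=\sigma).
\end{equation}

\smallskip\noindent\textbf{Step 1: separation.}
We claim that for each small $\delta>0$ there are $t,\e_1>0$ such that
\begin{equation}\label{sep}
u^{\sigma_1,\e'}-u^{\sigma,\e}\ge2t\quad\text{in }\Omega_\delta\qquad\text{whenever }0<2\e\le\e'\le\e_1 .
\end{equation}
Write $v=u^{\sigma_1,\e'}$. Since $m(\sigma_1)>m(\sigma)$, \eqref{upper} and \eqref{lower} show that for small $\delta$, and $\e_1$ small in terms of $\delta$,
\[
v-u^{s,\e}\ge c\delta\quad\text{on }\partial\Omega_\delta\qquad\text{for all }s\in[\sigma,1].
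\]
For $x_0\in\Omega_\delta$ and $\lambda\in(1,2)$ put
\[
\tilde u^s(x)=\lambda\,u^{s,\e}\big(x_0+\lambda^{-1}(x-x_0)\big).
\]
Dilations are isometries, so $f(\kappa[\tilde u^s])=s$. By the Lipschitz bound we can fix $\lambda>1$, depending on $\delta$ but not on $x_0,s,\e,\e'$, such that $\tilde u^s$ is defined on $\overline{\Omega_\delta}$ and $\tilde u^s<v$ on $\partial\Omega_\delta$.

For $s=1$ we have $\tilde u^1=\lambda\e<\e'\le v$. As $s$ decreases to $\sigma$, a first contact of $\tilde u^s$ with $v$ would be interior and would give $s\le\sigma_1$. Hence $\tilde u^\sigma<v$ in $\Omega_\delta$. At $x_0$ this reads
\[
v(x_0)-u^{\sigma,\e}(x_0)>(\lambda-1)u^{\sigma,\e}(x_0)\ge(\lambda-1)c\delta,
\]
which proves \eqref{sep}.

\smallskip\noindent\textbf{Step 2: existence.}
Given $\delta$, we now \emph{fix} $\e'=\min(\e_1,t/2)$ and $v=u^{\sigma_1,\e'}$. Let $\e\le\e'/2$. On $\partial\Omega$ we have $v-t<0<u^{\sigma,\e}$. On $\{u^{\sigma,\e}<v-t\}$ we have $t<v\le t/2+d/(2a)$. So $d\ge at$ there, and $u^{\sigma,\e}\ge cat$ by \eqref{lower}. Theorem~\ref{thm:int} and \eqref{sep} now give
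\[
|\kappa[u^{\sigma,\e}]|\le C(\delta)\quad\text{in }\Omega_\delta,\qquad\text{uniformly as }\e\to0 .
\]
By the interior Evans--Krylov and Schauder estimates, a subsequence converges uniformly on $\overline\Omega$, and smoothly on compact subsets, to an admissible solution $u$ of \eqref{P}. With $m=m(\sigma)$, it satisfies
\begin{equation}\label{lim}
\vt\ge\sigma-(1-\sigma)\mu R\ge2a,\qquad|u-md|\le Cd^2 .
\end{equation}
Its graph is closed in $\HH^{n+1}$, hence complete.

\smallskip\noindent\textbf{Step 3: behavior at infinity.}
Let $x_j\in\Omega$ be any sequence with $d_j=d(x_j)\to0$. For each $j$, choose coordinates in which the nearest boundary point is $0$ and $x_j=d_jE_n$. By \eqref{lim}, the solutions $\hat u_j(x)=u(d_jx)/d_j$ converge to $mx_n$ locally uniformly in $\{x_n>0\}$.

Let $q=(1+m^2)E_n$, and fix $r$ with $m\sqrt{1+m^2}<r<1+m^2$. Then $\overline{B_r(q)}\subset\{x_n>0\}$, and $3c_0:=V_{q,r}(E_n,m)>0$. On the graph of $\hat u_j$, the set $\{V_{q,r}>c_0\}$ lies over $B_r(q)$, where $\hat u_j\ge c$ for large $j$. So $V_{q,r}$ is bounded on this set, and $LV_{q,r}\ge c_0T-C$ by \eqref{amb} and \eqref{Vqr}. Proposition~\ref{prop:cut} applies with $\eta=(V_{q,r}-c_0)/C$. It bounds $\kappa[\hat u_j]$, and hence $D^2\hat u_j$, in a fixed neighborhood of $E_n$. In particular $D\hat u_j(E_n)\to mE_n$.

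Since the sequence was arbitrary, $\kappa[u]$ is bounded in $\Omega$, and $Du-mDd\to0$ at $\partial\Omega$. Thus $u\in C^1(\overline\Omega)$ and $\vt=\sigma$ on $\partial\Omega$. By \eqref{A}, $u|D^2u|$ is bounded, so $u^2\in C^{1,1}(\overline\Omega)$.

\smallskip\noindent\textbf{Step 4: uniqueness for $\mu=0$.}
In this case $\zeta=(\vt-\sigma)/u\ge0$, and $\zeta>0$ at the maximum point of $u$. By \eqref{Lzeta} and the strong maximum principle, $\vt>\sigma$ in $\Omega$. Suppose there is a second solution. Label the two solutions $u_1,u_2$ so that $t=\max(u_1-u_2)>0$. At a maximum point they have the same $\vt$, and $\tau=t/u_1\in(0,1)$. By \eqref{transl} and concavity,
\[
\sigma=F(A[u_2])\ge F(A[u_1-t])\ge(1-\tau)\sigma+\tau\vt>\sigma,
\]
a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}

Here $f=H_k^{1/k}$. Given $q\in\RR^n$ and $r,p>0$, set
\[
\Omega_0=\{|x|\le1,\ |x-q|\ge r\},\qquad V_1=V_{0,1},\qquad V_2=-V_{q,r},
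\]
where the subscripts $1,2$ are now labels. Define $\phi=(V_1^{-p}+V_2^{-p})^{-1/p}$ where $V_1,V_2>0$, and $\phi=0$ elsewhere in $\HH^{n+1}$. For a solution $u$ of \eqref{P}, let $U=\{(x,x_{n+1}):x\in\Omega,\ 0<x_{n+1}<u(x)\}$. The boundary of $U$ in $\HH^{n+1}$ is $\Sigma$.

\begin{lemma}\label{lem:two}
Suppose that $c>0$ satisfies
\begin{equation}\label{num}
1-\frac kn(1+p)\tau>\sigma^k(1+c^{-2}-\tau)^{k/2}\qquad\text{for }0\le\tau\le1+c^{-2}.
\end{equation}
If $\Omega_0\subset\Omega$ and $u\in C^2(\Omega)\cap C^0(\overline\Omega)$ is an admissible solution of \eqref{P}, then $\phi\le c$ on $\Sigma$. Consequently, a path in $\{\phi>c\}$ that tends to a point of $\Omega\times\{0\}$ lies in $U$.
\end{lemma}

\begin{proof}
Since $\Omega_0\cap\partial\Omega=\emptyset$, the function $\phi$ has compact support on $\Sigma$. Suppose that its maximum on $\Sigma$ exceeds $c$. At a maximum point put
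\[
\theta=(\phi/V_1)^p,\qquad\omega=d\log V_1-d\log V_2,\qquad\tau=\theta(1-\theta)|\omega|^2 .
\]
Then $d\log\phi=\theta\,d\log V_1+(1-\theta)\,d\log V_2$ and $d\theta=-p\theta(1-\theta)\omega$. By \eqref{Vqr} and $V_1,V_2>c$,
\[
\frac{\bn^2\phi}\phi=\bar g-(1+p)\theta(1-\theta)\,\omega\otimes\omega,\qquad
\frac{|\bn\phi|^2}{\phi^2}\le1+c^{-2}-\tau .
\]
The restriction of $\bn^2\phi/\phi$ to $T\Sigma$ has eigenvalues $(1-(1+p)\tau',1,\dots,1)$ with $0\le\tau'\le\tau$. On this vector $H_j=1-\frac jn(1+p)\tau'$, so it lies in $\Gamma_k$ by \eqref{num}. Now \eqref{conc}, \eqref{amb} and \eqref{num} give
\[
0\ge\frac{L\phi}\phi\ge\Big(1-\frac kn(1+p)\tau\Big)^{1/k}-\sigma(1+c^{-2}-\tau)^{1/2}>0,
\]
a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:sharp}}]
(1) For $1\le k\le n-1$ and $\tau\in[0,1]$ we have $(1-\tau)^{k/2}\le1-k\tau/n$, and the right side is at least $1/n$. By continuity, \eqref{num} holds for some small $p$ and large $c$. Take $q=0$. On the hemisphere $|X|=\sqrt r$,
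\[
V_1=V_2=\frac{1-r}{2x_{n+1}}\ge\frac{1-r}{2\sqrt r},
\]
so $\phi>c$ there when $r$ is small. If $\Omega=\{r/2<|x|<2\}$ carried a solution, Lemma~\ref{lem:two} would place this hemisphere in $U$. This is absurd, because its top lies over $0\notin\Omega$. Rescaling proves (1).

(2) Choose $r$ with $1/\Lambda<r<(1-\sigma)/\sigma$. We can then choose $y$ with
\[
rc_\sigma<y<\sqrt{(1-\sigma)/(1+\sigma)}.
\]
Let $\rho=r/\sqrt{1-\sigma^2}$, and for the moment let $q=\rho E_1$. The set $\{V_2\le c_\sigma\}$ is the ball of radius $\rho$ about $(q,rc_\sigma)$, which meets $\{x_1\le0\}$ only at $(0,rc_\sigma)$. Let $\ell$ be the segment from $P=(0,y)$ to $(-E_1/2,0)$. It avoids this ball and lies in the ball $\{V_1>c_\sigma\}$. Both $V_1$ and $V_2$ tend to $+\infty$ at its ideal endpoint, so $\inf_\ell\min(V_1,V_2)>c_\sigma$.

This remains true after we move $q$ slightly along the $x_1$-axis. We do so in such a way that $|q|<\rho$ and the spheres $\partial B_1(0)$ and $\partial B_r(q)$ are not tangent. Since $\phi\ge2^{-1/p}\min(V_1,V_2)$, we can fix $p$ large and $c>c_\sigma$ with $\phi>c$ on $\ell$. None of these choices depends on $n$. As $\sigma^2(1+c^{-2})<1$, condition \eqref{num} holds for all large $n$. Fix such an $n$.

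For small $\delta>0$ and $r'=r-2\delta$, there is a smooth domain with
\[
\Omega_0\subset\Omega\subset B_{1+2\delta}(0)\setminus B_{r'}(q),\qquad\cH\ge-1/r' .
\]
To see this, consider the $\delta$-neighborhood of $\Omega_0$. Its boundary is a $C^{1,1}$ hypersurface of revolution. It consists of pieces of two spheres, on which $\cH=1/(1+\delta)$ and $\cH=-1/(r-\delta)$, and of a piece of the $\delta$-tube about the edge of $\Omega_0$, if there is one. On the tube, $(n-1)\cH\ge1/\delta-C>0$. Mollify the profile curve near the junctions. Since $\cH$ is affine in the second derivative of the profile, this lowers $\inf\cH$ by an arbitrarily small amount.

Take $\delta$ so small that $(1+2\delta)/r'<\Lambda$ and $|q|<r'/\sqrt{1-\sigma^2}$. Then $\cH\ge-\Lambda/R$ with $R=1+2\delta$. Suppose that $\Omega$ carries a solution. By Lemma~\ref{lem:two}, $P\in U$. Since $r'c_\sigma<y$, also $(0,r'c_\sigma)\in U$. But this point lies in the connected set $\{V_{q,r'}>-c_\sigma\}$. That set misses $\Sigma$ by Lemma~\ref{lem:bar}(3) and contains points over $q\notin\Omega$, so it is disjoint from $U$. This contradiction completes the proof.
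\end{proof}

\end{document}
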